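\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand\Q{\mathbb{Q}}
\newcommand\N{\mathbb{N}}
\newcommand\E{\mathbb{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cW{\mathcal{W}}
\newcommand\cP{\mathcal{P}}
\newcommand\cD{\mathcal{D}}
\newcommand\avg[1]{\langle #1\rangle}

\title{Distances on random surfaces of every genus:\\ a sum over trivalent maps in closed form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance between two random points of a large random map has a limit law, the two-point function, which was found for the sphere in 1995 and for the torus in 2010.
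In genus $g$ this law is a sum of multiple integrals indexed by rooted trivalent maps with one face, or equivalently by certain closed linear lambda terms.
We evaluate the sum for all $g$ at once.
The planar answer solves the Weierstrass equation $Z''=6Z^2+4Z$. We prove that the answer in every genus comes from the same equation, with the ordinary product replaced by the Moyal product and the genus counted by $\hbar^2$.
The proof turns handles into kicks applied to a particle in a cubic potential, and recognizes the averaged motion as quantum mechanics.
It follows that the two-point function of the Brownian surface of any genus, taken with a $\chi^2$-distributed area, is a rational polynomial in $h$ and $\coth h$.
As an application, we identify its decay rates with differences of energy levels of the cubic anharmonic oscillator.
\end{abstract}

\section{Introduction}

Rooted trivalent maps are in bijection with linear lambda terms \cite{BGJ}. Zeilberger \cite{Zei} explained this by a Tutte-style decomposition, which counts both families through the equation $L=x+zL^2+z\,\partial_xL$.
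That equation sums over all surfaces together. This paper concerns the map side of the correspondence, and a basic question that arises once the surface is fixed: how far apart are two typical points of a large map of genus $g$?

The limit law of this distance is called the two-point function. It is a property of the Brownian surface of genus $g$, the scaling limit of random quadrangulations \cite{BM}.
Trivalent maps enter through the cut locus of a point, whose skeleton is a trivalent map with one face \cite{CMS}. In principle, one obtains the two-point function by integrating over the distances of the vertices of the skeleton and summing over all skeleta.
Rooted skeleta correspond to the closed linear lambda terms of genus $g$ with $2g$ abstractions, and their number grows quickly \cite{WL}:
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Genus & Rooted skeleta & Explicit two-point function\\
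\hline\hline
0 & -- & \cite{AW,BDG,Del}\\ \hline
1 & 1 & \cite{Gui}\\ \hline
2 & 105 & none previously\\ \hline
3 & 50050 & none previously\\ \hline
\end{tabular}
\end{center}
For general $g$, Chapuy \cite{Cha} characterized the law as a reweighting of a planar object. To our knowledge it has not been evaluated for any $g\geq2$, nor shown to be elementary.
We do both, for all $g$. There are three main points:
\begin{enumerate}
\item The generating series of the two-point functions of all genera is obtained from one closed equation,
\[ \partial_\tau^2Z=6\,Z\star Z+4Z, \]
by applying a linear functional which a growth condition determines uniquely (Theorem~\ref{thm:main}). With the ordinary product in place of $\star$, this is the classical planar equation. Deforming the product accounts for all of the handles.
\item In every genus the answer is a polynomial in $h$ and $\coth h$ with rational coefficients, found by a finite algebraic computation (Theorem~\ref{thm:closed}).
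\item The functional can be written down explicitly in terms of the cubic anharmonic oscillator, whose energy levels give the decay rates of the two-point function (Theorem~\ref{thm:spectrum}).
\end{enumerate}
These are statements about the scaling limit. We do not give formulas for maps of finite size.

Several ingredients come from earlier work. Our starting point is Chapuy's reweighting, together with the differential equation for the Brownian snake \cite{Dyn,LG}.
For a cubic potential, the quantum Liouville equation differs from the classical one by a single third derivative. This goes back to Wigner and Moyal \cite{Moy}, and reading that term as a formal noise is a familiar idea in phase-space quantum mechanics.
In physics, stochastic quantization of matrix models leads to fermions in a polynomial potential \cite{MP}, and its time variable has been interpreted as geodesic distance \cite{IK,JR}. That work suggests that an oscillator should appear, although we make no use of it.

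Sections~\ref{sec:maps} and~\ref{sec:star} give the background on random maps and on star products, and the latter states the main theorem.
Its proof occupies Sections~\ref{sec:kicks} and~\ref{sec:quantum}.
Section~\ref{sec:closed} derives the closed forms, and Section~\ref{sec:spectrum} describes the spectrum.

\section{Classical definitions for random maps}
\label{sec:maps}

Fix $g\geq1$. Choose uniformly a rooted bipartite quadrangulation of genus $g$ with $n$ faces, choose two independent uniform vertices, and multiply their graph distance by $(9/(8n))^{1/4}$.
As $n\to\infty$, the result converges in law to a random variable $D_g$, the distance between two uniform points of the Brownian surface of genus $g$ and unit area \cite{Cha,BM}.
As in the planar case, formulas are simplest when the area is randomized.

\begin{definition}
The {\bf two-point function} in genus $g$ is
\[ F_g(h)=\mathbb{P}\big(A^{1/4}D_g<h\big), \]
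where $A$ is independent of $D_g$ and has the $\chi^2$ distribution with $5g-1$ degrees of freedom.
\end{definition}
\noindent
No information is lost, since for $\operatorname{Re}r\geq0$ we have
\[ \E[D_g^r]=2^{-r/4}\,\frac{\Gamma\big(\frac{5g-1}2\big)}{\Gamma\big(\frac{5g-1}2+\frac r4\big)}\int_0^\infty h^r\,dF_g(h). \]

Let $\N_x$ be the excursion measure of the Brownian snake started at $x$, with duration $\sigma$ and head $(V_s)_{0\le s\le\sigma}$ \cite{LG}.
The duration is distributed as $ds/(2\sqrt{2\pi}\,s^{3/2})$.
When $\sigma=1$ and $x=0$, the head is the conditionally Gaussian process whose covariance between two times is the minimum of a normalized Brownian excursion between them. We write $\E$ for expectation under this law.
Other durations are obtained by scaling time by $\sigma$ and space by $\sigma^{1/4}$.
The occupation measure of $V$ has a continuous density $y\mapsto L^y$ \cite{BMJ}, and we put
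\[ K=\int (L^y)^3\,dy. \]
We need two known results. The first reflects the fact that a one-face trivalent map of genus $g$ can be made from a tree by identifying $g$ triples of points.

\begin{theorem}[Chapuy {\cite[Theorem 4]{Cha}}]\label{thm:chapuy}
We have $0<\E[K^g]<\infty$, and for every bounded continuous $\varphi$,
\[ \E[\varphi(D_g)]=\frac1{\E[K^g]}\,\E\Big[K^g\int_0^1\varphi(V_s-\min V)\,ds\Big]. \]
\end{theorem}

\begin{theorem}[\cite{Dyn,LG,Del}]\label{thm:snake}
For a bounded continuous function $f\geq\frac12$, the function
\[ v(x)=\N_x\Big(1-\mathbf 1_{\min V>0}\,\exp\Big(-\int f(y)L^y\,dy\Big)\Big) \]
satisfies $v''=4v^2-2f$ on $(0,\infty)$. For $f=\frac12$ it equals $\frac12+\frac3{2\sinh^2x}$.
\end{theorem}

\begin{proposition}\label{prop:M}
Let $M_g(h)=\N_h\big(\mathbf 1_{\min V>0}\,e^{-\sigma/2}K^g\big)$. Then $0<M_g(\infty)<\infty$, $M_g(0+)=0$, and $F_g(h)=M_g(h)/M_g(\infty)$.
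\end{proposition}
\begin{proof}
The snake is invariant under uniform re-rooting \cite{LGW}, which does not change $K$. Hence in Theorem~\ref{thm:chapuy} we may replace the integral by $\varphi(-\min V)$, where $-\min V>0$ almost surely.
Since $K$ scales as $\sigma^{5/2}$, the function $M_g(h)$ is a positive constant times
\[ \int_0^\infty s^{(5g-3)/2}e^{-s/2}\;\mathbb P\big(s^{1/4}D_g<h\big)\,ds. \qedhere \]
\end{proof}

\section{Basic definitions for star products}
\label{sec:star}

Let $\cF$ be the ring of formal power series $A=\sum A_{jk}(\tau)H^j\hbar^k$ whose coefficients are real-analytic on $(0,\infty)$ and meromorphic at $0$. A prime denotes $\partial_\tau$.

\begin{definition}
The {\bf Moyal product} and {\bf bracket} on $\cF$ are
\[ A\star B=\sum_{m,n\geq0}\frac{(-1)^n}{m!\,n!}\Big(\frac\hbar2\Big)^{m+n}(\partial_\tau^m\partial_H^nA)(\partial_\tau^n\partial_H^mB),
\qquad [A,B]=\frac{A\star B-B\star A}{\hbar}. \]
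A series $A$ has {\bf weight} at least $d$ if $A_{jk}=O(\tau^{d+6j+5k})$ as $\tau\to0$, for all $j,k$.
\end{definition}
\noindent
The product is associative, and it is reversed by $\hbar\mapsto-\hbar$. We have $[A,H]=A'$, and at $\hbar=0$ the bracket is the Poisson bracket $\{A,B\}$.
The operators $\partial_\tau$, $\partial_H$ and multiplication by $\hbar$ change weights by $-1$, $+6$ and $-5$ respectively. So weights add under $\star$, and the bracket adds a further $5$.

Put $z_0=1/\sinh^2\tau$, a solution of $z''=6z^2+4z$. Linearizing this equation gives the operator $\cP=\partial_\tau^2-4-12z_0$. Its kernel is spanned by $z_0'$ and
\[ w_1=\tfrac5{16}+\tfrac{15}{16}z_0+\tfrac{15}{32}\tau z_0'-\tfrac18\sinh^2\tau=-\tfrac1{14}\tau^4+O(\tau^6). \]
The solution of $z''=6z^2+4z$ with a pole at $0$ and with energy $\frac12z'^2-2z^3-2z^2=H$ is the Weierstrass function
\[ Z_0(\tau,H)=\wp\big(\tau;\tfrac43,-\tfrac8{27}-2H\big)-\tfrac13=z_0+w_1H+O(H^2). \]

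\begin{proposition}\label{prop:Z}
There is a unique series $Z=\sum w_{j,g}(\tau)H^j\hbar^{2g}$ of weight at least $-2$, with $w_{0,0}=z_0$ and $w_{1,0}=w_1$, such that
\begin{equation}\label{eq:Z}
Z''=6\,Z\star Z+4Z .
\end{equation}
It reduces to $Z_0$ at $\hbar=0$. Each $w_{j,g}$ is even, and continues analytically along any path avoiding $i\pi\mathbb Z$.
\end{proposition}
\begin{proof}
Order the indices by $g$ and then by $j$. After the first two, the coefficient of $H^j\hbar^{2g}$ in \eqref{eq:Z} reads $\cP w_{j,g}=\rho$, where $\rho$ is a quadratic expression in derivatives of earlier coefficients and is $O(\tau^{6j+10g-4})$.
The exponents of $\cP$ at $0$ are $-3$ and $4$, whereas $6j+10g-2>4$. Variation of constants, with integrals starting at $0$, therefore gives a unique solution which is $O(\tau^{6j+10g-2})$.
It is even by uniqueness, and can be continued wherever $z_0$ and $\rho$ can.
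Finally, $Z_0$ has weight at least $-2$ by the homogeneity of the Laurent coefficients of $\wp$.
\end{proof}

\begin{definition}
An {\bf admissible functional} is a series $\Lambda=\sum_g\hbar^{2g}\Lambda_g$ of linear forms on power series in $H$, where $\Lambda_0\varphi=\varphi(0)$ and, for $g\geq1$, $\Lambda_g\varphi$ is a finite linear combination of the derivatives $\varphi^{(n)}(0)$ with $n\geq1$. We also define the operator
\[ S=\sum_{n\geq0}\frac1{(2n+1)!}\Big(\frac{\hbar\,\partial_\tau\partial_H}2\Big)^{2n}. \]
\end{definition}

\begin{theorem}\label{thm:main}
There is exactly one admissible functional $\Lambda$ for which every coefficient $U_g$ of
\[ \Lambda[SZ](h)=\frac1{\sinh^2h}+\sum_{g\geq1}\hbar^{2g}U_g(h) \]
is bounded as $h\to\infty$. For this functional and every $g\geq1$, the limit $U_g(\infty)$ exists and is negative, and
\[ F_g(h)=U_g(h)/U_g(\infty). \]
\end{theorem}
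\noindent
Uniqueness can be settled immediately.

\begin{proposition}\label{prop:unique}
For $n\geq1$ we have $w_{n,0}\sim\gamma_ne^{2n\tau}$ as $\tau\to\infty$, with $\gamma_n\neq0$. Consequently at most one admissible functional makes all the $U_g$ bounded.
\end{proposition}
\begin{proof}
We have $\gamma_1=-1/32$. For $n\geq2$ we have $\cP w_{n,0}=6\sum_{0<j<n}w_{j,0}w_{n-j,0}$, and the kernel of $\cP$ is $O(e^{2\tau})$. By induction the asymptotic formula holds with $(4n^2-4)\gamma_n=6\sum\gamma_j\gamma_{n-j}$, so that $(-1)^n\gamma_n>0$.
If two admissible functionals first differ at order $\hbar^{2g}$, the corresponding functions $U_g$ differ by a nonzero finite combination of the $w_{n,0}$ with $n\geq1$, which is unbounded.
\end{proof}

\section{From surfaces to kicked trajectories}
\label{sec:kicks}

A {\bf family of kicks} is a measure $\xi=\sum_{i=1}^g\lambda_i\delta_{y_i}$ with times $y_i>0$ and small strengths $\lambda_i$. We consider the equation
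\begin{equation}\label{eq:kicked}
z''=6z^2+4z-\xi ,
\end{equation}
which says that the momentum $p=z'$ drops by $\lambda_i$ at time $y_i$.

Let $G$ be the Green function of $-\cP$ on $(0,\infty)$ built from $w_1$ and $z_0'$.
The logarithmic derivative of $z_0'$ is $\tanh-3\coth\leq-2\coth$.
The logarithmic derivative $r$ of $w_1$ starts at $+\infty$ and satisfies $r'>4-r^2$, so it stays above $2$. In particular $w_1$ does not vanish on $(0,\infty)$. These two inequalities give
\begin{equation}\label{eq:green}
0<G(x,y)\leq\tfrac12\tanh(y)\,e^{-2|x-y|}.
\end{equation}
No nonzero element of the kernel of $\cP$ is bounded. So for bounded $w$, the function $z_0+w$ solves \eqref{eq:kicked} if and only if
\begin{equation}\label{eq:fixed}
w=G\xi-6\,G(w^2).
\end{equation}
When $\xi$ has small total variation, the contraction principle gives a unique small solution $w^\xi$, which is analytic in the $\lambda_i$. We write $z^\xi=z_0+w^\xi$.

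\begin{proposition}\label{prop:bound}
If $\alpha_i\geq1$ for all $i$, then at $\lambda=0$ we have
\[ |\partial_\lambda^\alpha w^\xi(x)|\leq C_\alpha\,e^{-\max_i|x-y_i|}\prod_i\tanh y_i . \]
\end{proposition}
\begin{proof}
A first derivative equals $G(x,y_i)$. By \eqref{eq:fixed}, a higher derivative is $G$ applied to a sum of products of two lower derivatives, which between them involve every index $i$.
By induction such a product obeys the stated bound. Convolution with $e^{-2|x|}$ preserves this bound up to a constant.
\end{proof}

\begin{definition}
The {\bf average} over an interval $I$ of a quantity $B^\xi$ depending on the kicks is the formal series
\[ \avg{B^\xi}_I=\sum_{g\geq0}\frac1{g!}\Big(-\frac{\hbar^2}2\Big)^g\int_{I^g}\partial_{\lambda_1}^3\cdots\partial_{\lambda_g}^3B^\xi\big|_{\lambda=0}\,dy_1\cdots dy_g . \]
For $\tau\geq0$ we put $U^\tau(h)=\avg{z^\xi(h)}_{(\tau,\infty)}$, and we write $U=U^0$.
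\end{definition}
\noindent
This behaves like an expectation over a noise with independent increments. If $I$ is split into two intervals, one may average over each in turn, by the binomial theorem and Fubini.
Limits and estimates for series in $\hbar$ are always meant coefficientwise.
By Proposition~\ref{prop:bound}, $U^\tau(h)$ is well defined and continuous in $(\tau,h)$, and
\begin{equation}\label{eq:cutoff}
U^\tau(h)-U(h)=O(\tau^2)\quad\text{uniformly in }h .
\end{equation}

\begin{proposition}\label{prop:UM}
We have $\displaystyle U(h)=z_0(h)-\frac23\sum_{g\geq1}\frac1{g!}\Big(\frac{27\hbar^2}{128}\Big)^gM_g(h)$.
\end{proposition}
\begin{proof}
First let $\xi$ be a nonnegative continuous function with compact support and small integral. Apply Theorem~\ref{thm:snake} with $f=\frac12+\frac34\xi$. Then $z=\frac23v-\frac13$ solves \eqref{eq:kicked}, and $w=z-z_0$ is given by
\[ w(x)=\tfrac23\,\N_x\Big(\mathbf 1_{\min V>0}\,e^{-\sigma/2}\big(1-e^{-\frac34\int L^y\xi(dy)}\big)\Big). \]
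This is nonnegative, and it is bounded because $\int L^y\xi(dy)\leq\sigma\sup\xi$. Hence it solves \eqref{eq:fixed}, satisfies $0\leq w\leq G\xi$, and equals $w^\xi$.

Now let $\xi$ converge to a family of kicks with $\lambda_i\geq0$ and $y_i\neq x$. The left side converges, by \eqref{eq:fixed}. So does the right side, because $L$ is continuous and the event of reaching a given positive distance from $x$ has finite measure.
Differentiating from the right at $\lambda=0$, monotone convergence gives
\[ \partial_{\lambda_1}^3\cdots\partial_{\lambda_g}^3w^\xi(x)=-\tfrac23\big(-\tfrac{27}{64}\big)^g\,\N_x\Big(\mathbf 1_{\min V>0}\,e^{-\sigma/2}\prod_i(L^{y_i})^3\Big). \]
It remains to integrate over the $y_i$.
\end{proof}

The trajectory $z^\xi$ is fixed by conditions at both ends of the time axis, so its value at time $h$ depends on later kicks as well as earlier ones. We now separate the two dependences.

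Consider the $(z,p)$-plane near the curve $\Gamma=\{(z_0(\tau),z_0'(\tau)):\tau>0\}$. We use the coordinates $(\tau,H)$ defined by $z=Z_0$ and $p=Z_0'$.
The unkicked flow is translation in $\tau$, and its Hamiltonian is $H$. It follows that $\{\tau,H\}=1$, so the two coordinate systems have the same Poisson bracket.
Let $\cD$ be the space of series in $\hbar$ whose coefficients are distributions near $\Gamma$ of the form
\[ c\,\theta(H)+\sum_{n=0}^Nc_n(\tau)\,\delta^{(n)}(H), \]
where $\theta$ is the Heaviside function and $c$ is constant. When $c=0$, the integral over $H$ is $c_0(\tau)$.

Let $\Phi_t^\xi$ be the flow of \eqref{eq:kicked} from time $0$ to time $t$. It preserves area. Since a kick replaces $p$ by $p-\lambda$, for $B\in\cD$ we have
\begin{equation}\label{eq:dyson}
\avg{B\circ\Phi^\xi_t}_{(0,t)}=e^{t\cL}B,\qquad
\cL=p\,\partial_z+(6z^2+4z)\,\partial_p+\tfrac{\hbar^2}2\,\partial_p^3 .
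\end{equation}
Here $e^{t\cL}B$ means the solution of $\partial_tB_t=\cL B_t$ with $B_0=B$. The left side is precisely its Dyson expansion in powers of $\hbar^2$.

Fix the times of the kicks, and let $\tau$ range over a compact set. For small $\lambda$, the initial points whose energy vanishes after the last kick form a smooth curve $H=H^\xi(\tau)$, by the implicit function theorem.
The trajectory starting from such a point has a pole at time $-\tau$ and tends to $0$ at infinity. It is therefore $t\mapsto z^{\xi+\tau}(\tau+t)$, where $\xi+\tau$ denotes the kicks postponed by $\tau$. Put
\[ \Theta^\xi=\theta\big(H-H^\xi(\tau)\big),\qquad\Theta=\avg{\Theta^\xi}_{(0,\infty)} . \]
This average exists in $\cD$. Indeed $Z_0(\tau,H^\xi(\tau))=z^{\xi+\tau}(\tau)$ and $w_1(\tau)\neq0$, so the $\lambda$-derivatives of $H^\xi(\tau)$ are polynomials in those of $w^{\xi+\tau}(\tau)$. By Proposition~\ref{prop:bound}, the coefficients of the integrand are $O(e^{-\max y_i})$, locally uniformly in $\tau$.

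\begin{proposition}\label{prop:separate}
For every $t>0$ we have $e^{t\cL}\Theta=\Theta$ and, as distributions in $\tau$,
\begin{equation}\label{eq:separate}
\frac d{d\tau}\,U^\tau(\tau+t)=\int\big(e^{t\cL}\partial_p\Theta\big)(\tau,H)\,dH .
\end{equation}
\end{proposition}
\begin{proof}
Let $\eta$ consist of the kicks after time $t$, moved earlier by $t$. The flow carries the curve of $\xi$ to the curve of $\eta$ and preserves its two sides, so $\Theta^\xi=\Theta^\eta\circ\Phi_t^\xi$.
Averaging first over $(t,\infty)$ and then over $(0,t)$ gives the first claim, by \eqref{eq:dyson}.

For the second, note that $\partial_p\Theta^\eta=\{z,\Theta^\eta\}$ and that the flow preserves brackets. With $B=z\circ\Phi_t^\xi$ we obtain
\[ (\partial_p\Theta^\eta)\circ\Phi_t^\xi=\{B,\Theta^\xi\}=\delta\big(H-H^\xi(\tau)\big)\,\frac d{d\tau}B\big(\tau,H^\xi(\tau)\big). \]
Here $B(\tau,H^\xi(\tau))=z^{\xi+\tau}(\tau+t)$, whose average over $(0,\infty)$ is $U^\tau(\tau+t)$. Integrate in $H$ and average as before.

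In both arguments, the interchanges of integrals are justified by pairing with a test function and moving all derivatives onto it. The kicks before $t$ then range over a bounded set, and the dependence on the later ones is integrable by the estimate above.
\end{proof}

\section{From kicked trajectories to star products}
\label{sec:quantum}

Write $\ast$ for the Moyal product in the variables $(z,p)$, defined by the same formula as $\star$. The reason for introducing these products is the identity
\[ \cL B=\frac{B\ast H-H\ast B}\hbar,\qquad H=\tfrac12p^2-2z^3-2z^2 . \]
It holds because the only nonzero third derivative of $H$ is $\partial_z^3H=-12$. Thus $\cL$ is a derivation of $\ast$. We use $Z$ to change coordinates so that $\cL$ becomes $\partial_\tau$.

Say that a differential operator $\sum c_{rs}\partial_\tau^r\partial_H^s$ has weight at least $d$ if each $c_{rs}$ has weight at least $d+r-6s$. Weights add under composition.

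\begin{proposition}\label{prop:W}
There is a series of differential operators $\cW=1+O(\hbar^2)$, even in $\hbar$ and with coefficients in $\cF$, such that
\[ \cW(A\ast B)=\cW A\star\cW B,\qquad\cW1=1,\qquad\cW z=Z,\qquad\cW H=H, \]
\[ \cW\cL=\partial_\tau\cW,\qquad\cW\,\partial_pB=[Z,\cW B]. \]
Both $\cW$ and $\cW^{-1}$ have weight at least $0$.
\end{proposition}
\begin{proof}
Put $P=Z'$. By \eqref{eq:Z}, $[Z,P]'=[Z,Z'']=0$. The series $[Z,P]$ is thus independent of $\tau$ and has weight at least $0$, so only its constant term can be nonzero. That term is $\{Z_0,Z_0'\}=1$.

Polynomials in $z,p$ under $\ast$ form the Weyl algebra, in which the monomial $z^jp^k$ is the symmetrized product of its factors. Hence there is a homomorphism $\cW$ sending $z^jp^k$ to the symmetrized $\star$-product of $j$ copies of $Z$ and $k$ copies of $P$. It is even in $\hbar$, since changing the sign of $\hbar$ reverses products.

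To see that $\cW$ is a differential operator we use Taylor's formula, as in \cite{GS}. Expanding a polynomial $B$ at a point $(a,b)$ and then substituting $(a,b)=(Z_0,Z_0')$ gives
\begin{equation}\label{eq:taylor}
\cW B=\sum_{j,k}\frac{c_{jk}}{j!\,k!}\,\partial_z^j\partial_p^kB,\qquad
c_{jk}=\cW\big((z-a)^j(p-b)^k\big)\Big|_{(a,b)=(Z_0,Z_0')} .
\end{equation}
When the $\star$-product defining $c_{jk}$ is expanded, each power of $\hbar$ differentiates at most two factors, and each undifferentiated factor is $O(\hbar^2)$. So $c_{jk}=O(\hbar^{(j+k)/2})$, and the sum is finite at each order in $\hbar$.

The coefficient $c_{jk}$ has weight at least $-2j-3k$. The operators $\partial_z=\{\,\cdot\,,Z_0'\}$ and $\partial_p=\{Z_0,\cdot\,\}$ have weights at least $2$ and $3$. So $\cW$ has weight at least $0$, and so does its inverse.

The two intertwining relations hold on polynomials. For the first, $\cL$ and $\partial_\tau$ are derivations which correspond on the generators, by \eqref{eq:Z}. For the second, $\hbar\,\partial_pB=z\ast B-B\ast z$.
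These relations and multiplicativity are identities between (bi)differential operators, so they hold in general.
Finally, $\cW H$ is independent of $\tau$ because $\cL H=0$. It is even in $\hbar$ and has weight at least $-6$, so it does not involve $\hbar$, and therefore equals $H$.
\end{proof}
\noindent
These operators act on $\cD$, because $\delta^{(n)}(H)$ sees only finitely many Taylor coefficients in $H$, and every term of $\cW-1$ differentiates its argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f=\cW\Theta$. Proposition~\ref{prop:W} shows that $\cW e^{t\cL}=e^{t\partial_\tau}\cW$, where $e^{t\partial_\tau}$ is translation by $t$. By Proposition~\ref{prop:separate}, $f$ is invariant under translation in $\tau$. Hence $f$ is $\theta(H)$ plus a series in $\hbar^2$ of finite sums of the $\delta^{(n)}(H)$ with constant coefficients. This means that
\[ \Lambda\varphi=\int\varphi\,\partial_Hf\,dH \]
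is an admissible functional.

Since $f$ depends only on $H$, the definition of the bracket and an integration by parts give
\begin{equation}\label{eq:R}
R(\tau):=\int[Z,f]\,dH=\sum_{n\geq0}\frac{(\hbar/2)^{2n}}{(2n+1)!}\int\partial_\tau^{2n+1}Z\;\partial_H^{2n+1}f\,dH=\partial_\tau\,\Lambda[SZ].
\end{equation}
The right side of \eqref{eq:separate} can now be written as
\[ \int\cW^{-1}\big(e^{t\partial_\tau}[Z,f]\big)\,dH , \]
which is smooth in $\tau$. We claim that it tends to $R(t)$ as $\tau\to0$.

The identity term of $\cW^{-1}$ contributes $R(t+\tau)$. Any other term has the form $\hbar^kc(\tau,H)\partial_\tau^r\partial_H^s$ with $k\geq1$. It acts on distributions $\kappa(\tau)\delta^{(n)}(H)$ in which $\kappa$ is smooth at $\tau=0$, because $t>0$. Its contribution is
\[ \pm\,\hbar^k\,\kappa^{(r)}(\tau)\;\partial_H^{s+n}c(\tau,0)=O(\tau^{5k+r+6n}), \]
since $\cW^{-1}$ has weight at least $0$. This proves the claim.

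Integrating \eqref{eq:separate} from $0$ to $b$ and using \eqref{eq:cutoff}, we get $U(t+b)-U(t)=bR(t)+o(b)$. Both $U$ and $R$ are continuous, so $U'=R$. By \eqref{eq:R}, $U-\Lambda[SZ]$ is independent of $h$.

At order $\hbar^0$ both series equal $z_0$. At each higher order both tend to $0$ as $h\to0$. For $U$ this follows from Propositions~\ref{prop:M} and~\ref{prop:UM}. For $\Lambda[SZ]$ it holds because $SZ$ has weight at least $-2$, so that every coefficient of $SZ-z_0$ vanishes at $0$, and because $\Lambda_g1=0$ for $g\geq1$.

Hence $U=\Lambda[SZ]$. By Proposition~\ref{prop:UM}, $U_g$ is a negative multiple of $M_g$, and Propositions~\ref{prop:M} and~\ref{prop:unique} complete the proof.
\end{proof}

\section{Closed forms in every genus}
\label{sec:closed}

Solving \eqref{eq:Z} by variation of constants involves iterated integrals, which one would expect to produce polylogarithms. They never appear.

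\begin{proposition}\label{prop:ring}
Every $w_{j,g}$ belongs to $\Q[\tau,\coth\tau,e^{\pm2\tau}]$.
\end{proposition}
\begin{proof}
We study the inverse change of coordinates. Let $T=\cW^{-1}\tau=\sum\hbar^{2g}T_g$, so that $T_0=\tau$ and $\cL T=1$.
Take $(z,H)$ as coordinates for the moment. Then $\partial_\tau=p\,\partial_z$ and $\partial_p=p\,\partial_H$, where $p^2=4z^3+4z^2+2H$. The equation $\cL T=1$ becomes
\begin{equation}\label{eq:T}
\partial_zT_0=1/p,\qquad\partial_zT_g=-\tfrac12\big(p^2\partial_H^3+3\,\partial_H^2\big)T_{g-1}.
\end{equation}
The Taylor coefficients in $H$ of each $T_g$ vanish at $z=\infty$, because $T$ has weight at least $1$ and the derivative $p^{-1}\partial_p$ has weight at least $6$.

Put $c=\sqrt{1+z}$ and $\vartheta=\operatorname{artanh}(1/c)$. On $\Gamma$ these are $\coth\tau$ and $\tau$. Let $\mathcal C$ be the space of functions $r(c)+b(z)\vartheta$, where $b\in\Q[z]$ and $r\in\Q(c)$ is odd with poles only at $0,\pm1,\infty$.

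This space is stable under multiplication by $z$, and each of its elements has an antiderivative in $\mathcal C$ with respect to $z$.
Indeed $dz=2c\,dc$ and $d\vartheta=-dc/(c^2-1)$, so an integration by parts reduces the problem to an even rational function of $c$. Such a function has no residue at $0$ and opposite residues at $\pm1$.
Moreover, elements of $\mathcal C$ are odd in $1/c$, so they have no constant term at $z=\infty$.
The coefficients of $1/p$ lie in $\mathcal C$. By \eqref{eq:T} and induction, so do those of every $T_g$.

The derivative in $H$ at fixed $\tau$ is $\partial_H-(\partial_HT_0)\,p\,\partial_z$, which preserves series with coefficients in $\Q(c)[\vartheta]$. Returning to the coordinates $(\tau,H)$, it follows that $T$, $Z_0$ and $Z_0'$ have coefficients in the differential ring $\mathcal R=\Q(e^{2\tau})[\tau]$.
Now $\cW^{-1}$ is a homomorphism sending $\tau$ to $T$ and $H$ to $H$. Formula \eqref{eq:taylor}, with the two coordinate systems exchanged, shows that its coefficients lie in $\mathcal R[[H,\hbar]]$. The same then holds for its inverse $\cW$, and for $Z=\cW z$.

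Thus $w_{j,g}=\sum_kr_k(e^{2\tau})\tau^k$ with rational functions $r_k$. Suppose that some $r_k$ has a pole at $e^{2\tau_0}\neq1$. The leading polar coefficient of $w_{j,g}$ at $\tau_0+i\pi n$ is then a nonzero polynomial in $n$, contradicting Proposition~\ref{prop:Z}. So the $r_k$ have poles only at $0$, $1$ and $\infty$.
\end{proof}

\begin{theorem}\label{thm:closed}
For every $g\geq1$, the two-point function $F_g(h)$ is a polynomial in $h$ and $\coth h$ with rational coefficients.
\end{theorem}
\begin{proof}
Suppose that $\Lambda_1,\dots,\Lambda_{g-1}$ are rational. Then $U_g$ is a known element of $\Q[h,\coth h,e^{\pm2h}]$ plus a combination of the $w_{n,0}$ whose coefficients are those of $\Lambda_g$.
By Proposition~\ref{prop:unique}, cancelling the growing exponentials from the top down is a triangular system over $\Q$. So $\Lambda_g$ is rational and $U_g$ lies in the same ring.

Write $U_g=\sum_kr_k(e^{2h})h^k$. This function is even and is bounded at $+\infty$, hence also at $-\infty$. So no $r_k$ has a pole at $0$ or $\infty$, and each is a polynomial in $\coth h$. The limit $U_g(\infty)=r_0(\infty)$ is rational.
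\end{proof}
\noindent
The proof is an algorithm: compute finitely many coefficients of $Z$, then cancel the growing exponentials.

\begin{example}\label{ex:torus}
Write $s=1/\sinh^2h$ and $c=\coth h$. For $g=1$ we need
\[ 2^{14}\,w_{2,0}=\frac{128}{s^2}+\frac{3216}s-5640-16920s+hc\Big(6120s-\frac{1920}s\Big)+1800h^2(4s+6s^2). \]
The growing terms cancel for $\Lambda_1\varphi=\frac1{32}\varphi'(0)-\frac16\varphi''(0)$. Then
\[ U_1=w_{0,1}+\tfrac1{12}w_{2,0}''+\tfrac1{32}w_1-\tfrac13w_{2,0}=-\tfrac1{448}h^4+O(h^6), \]
and this function satisfies
\[ \cP U_1=6s''w_{2,0}-\tfrac32(w_1')^2+(6+24s)w_1^2 . \]
The solution is $U_1=-\frac3{64}F_1$, where
\[ F_1(h)=1+\tfrac{155}4s+\tfrac{195}4s^2-\tfrac5{16}\,hc\,(62s+81s^2)-\tfrac{75}{16}\,h^2(4s^2+5s^3). \]
This case was first solved by Guitter \cite{Gui}, by integrating directly over the skeleton.
\end{example}

\section{The two-point function and the cubic oscillator}
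\label{sec:spectrum}

We recall the quantum Birkhoff normal form (see, for example, \cite{CV}). Consider the algebra $\Q[[z,p,\hbar]]$ under $\ast$, where $z,p,\hbar$ have degrees $1,1,2$.
By conjugating away, degree by degree, the terms of $H$ which do not commute with its quadratic part, one finds elements $X=\frac12(p-2z)+\cdots$ and $Y=\frac12(p+2z)+\cdots$ such that
\[ YX-XY=\hbar,\qquad H=E(J),\qquad J=\tfrac12(XY+YX). \]
Here juxtaposition denotes $\ast$, and
\[ E(J)=2J+\tfrac{15}{16}J^2+\tfrac7{64}\hbar^2+\cdots \]
is a power series in $J$ and $\hbar^2$.
The series $-E(-(n+\frac12)\hbar)$ is the Rayleigh--Schr\"odinger expansion of the $n$th energy level of the oscillator $-\frac12\hbar^2\partial_z^2+2z^2+2z^3$.
Every element of the algebra has an expansion in $X$, $Y$ and $J$, and in particular
\begin{equation}\label{eq:zexp}
z=\sum_{m\geq0}X^m\alpha_m(J)+\sum_{m\geq1}\beta_m(J)Y^m ,
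\end{equation}
where $\alpha_m,\beta_m$ are power series in $J$ and $\hbar$. Inverting $E$, we may also regard $J$ as a power series in $H$ and $\hbar^2$.

\begin{theorem}\label{thm:spectrum}
The functional of Theorem~\ref{thm:main} is given by $\Lambda(J^n)=B_n(\frac12)\,\hbar^n$, where $B_n$ is the Bernoulli polynomial. Moreover there are series $c_{jk}\in\Q[[\hbar]]$ such that
\[ U(h)=U(\infty)+\sum_{j,k\geq0}c_{jk}\,e^{-\mu_{jk}h},\qquad
\mu_{jk}=\frac{E\big((k+\frac12)\hbar\big)-E\big(-(j+\frac12)\hbar\big)}\hbar . \]
\end{theorem}
\noindent
Since $\mu_{jk}=2(j+k+1)+O(\hbar)$, the last identity makes sense at each order in $\hbar$ as an expansion in powers of $e^{-2h}$.

\begin{proof}
By Proposition~\ref{prop:ring}, we may expand $Z$ at $\tau=\infty$ in the ring $\Q[\tau]((x))[[H,\hbar]]$, where $x=e^{-2\tau}$. Give $\tau,x,H,\hbar$ the degrees $0,1,2,2$. The product $\star$ respects this grading.

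We claim that all terms of $Z$ have degree at least $1$, that is, that $w_{j,g}$ has $x$-adic valuation at least $1-2j-4g$. This is clear for $z_0$ and $w_1$. For the later coefficients, the induction in Proposition~\ref{prop:Z} gives a right-hand side of valuation at least $2-2j-4g$, while $\cP=\partial_\tau^2-4+O(x)$ has a kernel of valuation at least $-1$. The claim follows.

So $\cW$ extends from polynomials to $\Q[[z,p,\hbar]]$. We keep the names $X,Y,J$ for the images, with juxtaposition now denoting $\star$.
Since $\cW H=H$, the image $J$ is the power series in $H$ and $\hbar^2$ described above, and \eqref{eq:zexp} becomes an expansion of $Z$. The element $X$ is invertible, as it reduces to a series $-8x+O(x^2)$ with constant coefficients when $H=\hbar=0$.
We have
\[ \varphi(J)X=X\varphi(J+\hbar),\qquad Y\varphi(J)=\varphi(J+\hbar)Y,\qquad Y^mX^m=\prod_{j<m}\big(J+(j+\tfrac12)\hbar\big). \]
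The first two are identities of differential operators in $\varphi$, so they also hold when $\varphi$ is a distribution.

Now define
\[ \tilde f=\frac{\hbar\partial_J/2}{\sinh(\hbar\partial_J/2)}\,\theta(J). \]
The associated functional $\tilde\Lambda\varphi=\int\varphi\,\partial_H\tilde f\,dH$ is admissible, and $\tilde\Lambda(J^n)=B_n(\frac12)\hbar^n$. Also
\[ \tilde f(J+m\hbar)-\tilde f(J)=\hbar\sum_{j<m}\delta_j,\qquad\text{where }\delta_j=\delta\big(J+(j+\tfrac12)\hbar\big). \]
Substituting \eqref{eq:zexp}, we get
\[ [Z,\tilde f]=\sum_{m\geq1}\sum_{j<m}\Big(\beta_m(J)\,\delta_jY^m-X^m\alpha_m(J)\,\delta_j\Big). \]

For $j<m$ we have $\delta_jY^mX^m=0$, and hence $\delta_jY^m=0$. So the first terms vanish.
Each remaining term is a multiple of $\Delta=X^m\delta_j$ by an element of $\Q[[\hbar]]$. With $k=m-1-j$,
\[ \Delta\star H=E\big(-(j+\tfrac12)\hbar\big)\Delta,\qquad H\star\Delta=E\big((k+\tfrac12)\hbar\big)\Delta . \]
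Therefore $\Delta'=[\Delta,H]=-\mu_{jk}\Delta$, and $\int\Delta\,dH$ is a constant multiple of $e^{-\mu_{jk}\tau}$.

By the computation \eqref{eq:R}, $\partial_\tau\tilde\Lambda[SZ]$ is a sum of such exponentials. It decays exponentially at every order in $\hbar$, so $\tilde\Lambda[SZ]$ is bounded at infinity. Proposition~\ref{prop:unique} gives $\tilde\Lambda=\Lambda$, and integrating in $\tau$ gives the expansion of $U$.
\end{proof}

\begin{corollary}
For every $g\geq1$, as $h\to\infty$,
\[ 1-F_g(h)\sim\frac4{g!\,|U_g(\infty)|}\Big(\frac{465\,h}{512}\Big)^ge^{-2h}. \]
\end{corollary}
\begin{proof}
Only the term $j=k=0$ contributes to the coefficient of $e^{-2h}$, and $\mu_{00}$ is even in $\hbar$. Comparison with $z_0$ and with Example~\ref{ex:torus} gives $c_{00}=4+O(\hbar^2)$ and $\mu_{00}=2-\frac{465}{512}\hbar^2+O(\hbar^4)$. At order $\hbar^{2g}$, the highest power of $h$ in $c_{00}e^{-\mu_{00}h}$ therefore occurs in the term $\frac4{g!}(\frac{465}{512}h)^ge^{-2h}$.
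\end{proof}

\end{document}
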